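\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,titlesec}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corr}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{ques}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\titleformat{\subsubsection}[runin]{\itshape}{\thesubsubsection}{5pt}{}[\ --]
\renewcommand{\thesubsubsection}{(\alph{subsubsection})}

\title{Recovering an imperfect field\\ from its Milnor ring modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a field of characteristic $p>0$ with $[L:L^p]\geq p^2$. We prove that
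the graded ring $K_*^M(L)/p$ determines $L$ among all fields, and that its
automorphisms are those of $L$, up to scalars. No finiteness hypothesis is
needed. More generally, every non-degenerate homomorphism
$K^M_*(F)/p\to K^M_*(L)/p$, with $F$ an arbitrary field, comes from a unique
place.
\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Un corps $L$ de caract\'eristique $p>0$ tel que $[L:L^p]\geq p^2$ est
d\'etermin\'e, parmi tous les corps, par l'anneau gradu\'e $K_*^M(L)/p$. Plus
g\'en\'eralement, tout homomorphisme non d\'eg\'en\'er\'e
$K^M_*(F)/p\to K^M_*(L)/p$ provient d'une unique place.
\end{abstract}

\section{Introduction}

Let $F$ be a field, $p$ a prime number and
\[ k_*(F)=K_*^M(F)/p \]
the Milnor ring of $F$ modulo $p$. It is generated by $F^\times/F^{\times p}$,
and the addition of $F$ enters only through the Steinberg relations
$\{x,1-x\}=0$. The \emph{reconstruction problem} asks which fields can be
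recovered from this ring.

The problem has mostly been studied for function fields of transcendence degree
at least two, in connection with Bogomolov's programme in birational anabelian
geometry. Bogomolov and Tschinkel recovered such a field from its
\emph{integral} Milnor $K$-theory when the ground field is algebraically closed
of characteristic $0$ \cite{BT}, and Cadoret and Pirutka extended this to
perfect ground fields \cite{CP}. Modulo a prime different from the
characteristic, Topaz proved a reconstruction theorem in transcendence degree at
least five, with the rational subgroups as additional data \cite{Top}. In
characteristic $2$ there is an older result which needs no finiteness at all.
Baeza and Moresi showed that two fields of characteristic $2$, of degree greater
than $2$ over their subfields of squares, are isomorphic as soon as their Witt
rings are \cite{BM}.

Our aim is to solve the reconstruction problem when $p$ is the characteristic,
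for every prime $p$ and without any finiteness hypothesis. Let $L$ be a field of
characteristic $p$ with $[L:L^p]\geq p^2$, and let $F$ be \emph{any} field. We
prove that the natural map
\[ \Fp^\times\times\Isom(F,L)\longrightarrow
   \Isom\bigl(k_*(F),k_*(L)\bigr) \]
is bijective (Theorem \ref{thm:isom}). The field $L$ may be complete, separably
closed, or of infinite degree over $L^p$. The characteristic of $F$ is not
prescribed, and the bound $p^2$ cannot be lowered (\S\ref{sec:sharp}).

The proofs in \cite{BT,CP} find the lines of a projective space inside a
multiplicative group and then apply the fundamental theorem of projective
geometry. We also rely on collinearity, but in a different space. The
differential symbol sends three elements of $F^\times$ with sum zero to three
collinear points of the affine space $\Omega^1_L$, and the ratio of three
collinear points is an element of $L$. This gives a formula for the field
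homomorphism that we are looking for. As the formula involves no inverse map, it
applies to homomorphisms too: every non-degenerate homomorphism
$k_*(F)\to k_*(L)$ comes from a place (Theorem \ref{thm:place}). A result of
the same shape, for multiplicative maps preserving algebraic dependence, is due
to Bogomolov, Rovinsky and Tschinkel \cite{BRT}.

We first collect what is needed about logarithmic differentials and places
(Section \ref{sec:log}). We then construct the place attached to a homomorphism
(Section \ref{sec:place}). The isomorphism theorem follows, and so does a
consequence in characteristic $0$ for the fraction fields of Cohen rings
(Section \ref{sec:isom}). Some remarks on the hypotheses close the text.

\subsubsection*{Notations}
The following conventions are used throughout.
\begin{itemize}
\item $p$ is a fixed prime, $F$ is an arbitrary field and $L$ is a field of
characteristic $p$.
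\item Homomorphisms between the rings $k_*$ are homomorphisms of graded rings.
\item For $n\in\Fp^\times$, we write $[n]$ for the automorphism of $k_*(F)$
which multiplies $k_i(F)$ by $n^i$.
\item $\Omega_L^i$ is the space of absolute differential $i$-forms. A
\emph{line} in $\Omega^1_L$ is an affine line over $L$, and \emph{independent}
means linearly independent over $L$, unless another field is named.
\end{itemize}

\section{Logarithmic differentials and places}\label{sec:log}

In this section we recall the description of $k_*(L)$ by differential forms. We
then introduce the homomorphisms to be classified.

\subsection{The Milnor ring modulo $p$}

\subsubsection{Definition}
The ring $k_*(F)$ is the quotient of the tensor algebra of the $\Fp$-vector
space $k_1(F)=F^\times/F^{\times p}$ by the ideal generated by the tensors
$\{x\}\otimes\{1-x\}$ with $x\neq 0,1$. The relation $\{x,-x\}=0$ follows
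\cite[\S1]{Mil}. In characteristic $p$ we have $\{-1\}=0$, hence $\{x,x\}=0$.

\subsubsection{The differential symbol}
The kernel of $d:L\to\Omega_L^1$ is $L^p$, and $\dim_L\Omega^1_L\geq2$ if and
only if $[L:L^p]\geq p^2$. By the Bloch--Gabber--Kato theorem
\cite[Thm.~2.1]{BK}, the homomorphism
\begin{equation}\label{eq:bgk}
\dlog:k_i(L)\to\Omega_L^i,\qquad
\{a_1,\dots,a_i\}\mapsto\frac{da_1}{a_1}\wedge\dots\wedge\frac{da_i}{a_i},
\end{equation}
is injective. In particular, $k_2(L)\neq0$ if and only if $[L:L^p]\geq p^2$.

An element $a\in L\smallsetminus L^p$ is transcendental over $\Fp$, and
\begin{equation}\label{eq:ratio}
\dlog(1-a)=\frac{a}{a-1}\,\dlog a .
\end{equation}
So $\{a\}$ and $\{1-a\}$ are linearly independent over $\Fp$.

\subsubsection{Proportional forms}
A $1$-form is \emph{logarithmic} if it equals $\dlog a$ for some
$a\in L^\times$.

\begin{lemma}\label{lem:cartier}
Let $\eta\neq0$ be logarithmic, and let $c\in L$ be such that $c\eta$ is
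logarithmic. Then $dc\wedge\eta=0$. If $dc=0$, then $c\in\Fp$.
\end{lemma}

\begin{proof}
Logarithmic forms are closed, which gives the first assertion. If $dc=0$, write
$c=b^p$. The Cartier operator $C$ fixes logarithmic forms and satisfies
$C(b^p\eta)=bC(\eta)$ \cite[\S9.2]{GS}. Hence $b^p\eta=b\eta$, so $b\in\Fp$.
\end{proof}

\subsection{Specialisation}\label{sec:spec}

\subsubsection{Places}
A \emph{place} from $F$ to $L$ is a valuation ring $\Ocal$ of $F$ together with
a ring homomorphism $\sigma:\Ocal\to L$ whose kernel is the maximal ideal $M$ of
$\Ocal$. We allow $\Ocal=F$. In that case $\sigma$ is an embedding of fields,
and $\sigma_*$ denotes the induced map on $k_*$.

The value group of $\Ocal$ is torsion free, so $\Ocal^\times/\Ocal^{\times p}$
is a subspace of $k_1(F)$. For $n\in\Fp^\times$, the map
$\{u\}\mapsto n\{\sigma(u)\}$ on this subspace therefore extends to a linear map
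$f:k_1(F)\to k_1(L)$. Any such extension respects the Steinberg relations. This
is clear when $x$ and $1-x$ are units. Otherwise one of $x$, $1-x$, $1/x$ lies
in $M$, and then $f\{1-x\}=0$, $f\{x\}=0$ or $f\{1-x\}=f\{x\}$ respectively. We
thus obtain a homomorphism $f:k_*(F)\to k_*(L)$, called a \emph{specialisation}.

\subsubsection{Non-degenerate homomorphisms}
The three cases just met suggest how to recognise units in terms of $f$.

\begin{defin}
Let $f:k_*(F)\to k_*(L)$ be a homomorphism. An element
$x\in F\smallsetminus\{0,1\}$ is \emph{regular} if the classes $0$, $f\{x\}$ and
$f\{1-x\}$ are pairwise distinct. We call $f$ \emph{non-degenerate} if there are
regular elements $x,y$ with $f\{x,y\}\neq0$.
\end{defin}

By \eqref{eq:bgk} and \eqref{eq:ratio}, a specialisation is non-degenerate if
and only if $\sigma(\Ocal)$ contains two elements $a,b$ with $da\wedge db\neq0$
in $\Omega_L^2$.

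\section{The reconstruction, the case of homomorphisms}\label{sec:place}

In this section we show that there are no other non-degenerate homomorphisms.

\begin{thm}\label{thm:place}
Let $F$ be a field, $L$ a field of characteristic $p$ and $f:k_*(F)\to k_*(L)$
a non-degenerate homomorphism. There is a unique triple $(\Ocal,\sigma,n)$,
consisting of a place $\sigma:\Ocal\to L$ from $F$ to $L$ and a scalar
$n\in\Fp^\times$, such that
\[ f\{u\}=n\{\sigma(u)\}\qquad\text{for all }u\in\Ocal^\times. \]
\end{thm}

\subsection{The strategy}

The proof has three steps.
\begin{enumerate}[(i)]
\item \emph{Define $\sigma$ on regular elements.} Formula \eqref{eq:ratio} tells
us how to read $\sigma(x)$ off the ratio of two forms. The theorem of Menelaus
shows that $\sigma$ is multiplicative on pairs in general position.
\item \emph{Find the scalar.} The forms involved are logarithmic, so Lemma
\ref{lem:cartier} allows us to compare $f\{x\}$ with $\{\sigma(x)\}$.
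\item \emph{Extend $\sigma$ to a valuation ring.} An arbitrary element is tested
by multiplying it with a general regular element, as in Weil's construction of
a group from a group chunk. The maximal ideal is detected as in the theory of
rigid elements \cite{War,AEJ}.
\end{enumerate}

\subsection{Basic objects}

We fix a non-degenerate $f$ and consider the group homomorphism
\[ \omega:F^\times\to\Omega^1_L,\qquad \omega(x)=\dlog f\{x\}. \]
Its values are logarithmic, and $\omega(x)\wedge\omega(1-x)=0$ for $x\neq0,1$.
Let $U$ be the set of regular elements. By \eqref{eq:bgk}, we can fix
$x_0,y_0\in U$ with $\omega(x_0)$ and $\omega(y_0)$ independent.

\subsubsection{Ratios}
The relation $\{x,-x\}=0$ gives $\omega(x)\wedge\omega(-1)=0$ for every $x$.
Taking $x=x_0$ and $x=y_0$, we get $\omega(-1)=0$. Applying the Steinberg
relation to $a/c$, we then find that for $a,b,c\in F^\times$,
\begin{equation}\label{eq:coll}
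c=a\pm b\quad\Longrightarrow\quad
\omega(a),\ \omega(b),\ \omega(c)\text{ are collinear.}
\end{equation}

If $\omega(x)\neq0$, there is a unique $r(x)\in L$ with
\[ \omega(1-x)=r(x)\,\omega(x). \]
We call such an $x$ \emph{small} if $r(x)=0$ and \emph{large} if $r(x)=1$. In
all other cases $x$ is regular. We have $r(1/x)=1-r(x)$, so inversion exchanges
small and large elements. For $x\in U$ we also have $r(1-x)=1/r(x)$, and we put
\[ \sigma(x)=\frac{r(x)}{r(x)-1}\in L\smallsetminus\{0,1\}. \]
The set $U$ is stable under $x\mapsto1/x$ and $x\mapsto1-x$, and
\begin{equation}\label{eq:sym}
\sigma(1/x)=1/\sigma(x),\qquad \sigma(1-x)=1-\sigma(x).
\end{equation}

\begin{lemma}\label{lem:menelaus}
Let $x\in F^\times$ and $y\in U$, with $\omega(x)$ and $\omega(y)$ independent.
\begin{enumerate}[(i)]
\item If $x$ is small, then $xy$ is small.
\item If $x\in U$, then $xy\in U$ and $\sigma(xy)=\sigma(x)\sigma(y)$.
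\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:sym} we may treat $x/y$ instead of $xy$. Put $\alpha=\omega(x)$ and
$\beta=\omega(y)$. Note that $x\neq y$ and that $x-y=(1-y)-(1-x)$. By
\eqref{eq:coll}, the point $\omega(x-y)$ lies on the line through $\alpha$ and
$\beta$, and also on the line through the distinct points $r(x)\alpha$ and
$r(y)\beta$. So there are $u,v,\lambda\in L$ with
\[ \omega(x-y)=u\alpha+v\beta,\qquad u+v=1,\qquad
   u=\lambda r(x),\qquad v=(1-\lambda)r(y). \]
Subtracting $\beta$ gives $\omega(1-x/y)=u(\alpha-\beta)$, that is, $r(x/y)=u$.
If $x$ is small, then $u=0$, which proves (i).

Suppose that $x\in U$. Then $u/r(x)+v/r(y)=1$. Since $1/r=1-1/\sigma$ and
$u+v=1$, this reads
\[ \frac{u}{\sigma(x)}+\frac{v}{\sigma(y)}=0 . \]
Hence $u$ and $v$ are both non-zero. So $x/y$ is regular, and
$\sigma(x/y)=-u/v=\sigma(x)/\sigma(y)$.
\end{proof}

By induction on $i\geq0$, the lemma gives
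\begin{equation}\label{eq:powers}
x_0^iy_0\in U\qquad\text{and}\qquad
\sigma(x_0^iy_0)=\sigma(x_0)^i\sigma(y_0),
\end{equation}
because $\omega(x_0)$ and $i\omega(x_0)+\omega(y_0)$ are always independent.

\subsubsection{The scalar}
So far we have not used that the values of $\omega$ are logarithmic.

\begin{lemma}\label{lem:scalar}
There is $\mu\in\Fp^\times$ such that $\dlog\sigma(x)=\mu\,\omega(x)$ for all
$x\in U$.
\end{lemma}

\begin{proof}
Let $x\in U$. Lemma \ref{lem:cartier} gives $dr(x)\wedge\omega(x)=0$, so
$\dlog\sigma(x)=\mu(x)\omega(x)$ for some $\mu(x)\in L$. If $x,y\in U$ have
independent images under $\omega$, Lemma \ref{lem:menelaus} gives
\[ \mu(xy)\bigl(\omega(x)+\omega(y)\bigr)=\mu(x)\omega(x)+\mu(y)\omega(y), \]
whence $\mu(x)=\mu(y)$. For each $x\in U$, the form $\omega(x)$ is independent
of $\omega(x_0)$ or of $\omega(y_0)$. So $\mu(x)$ is a constant $\mu\in L$.

The forms $\mu\omega(x_0)$ and $\mu\omega(y_0)$ are logarithmic. By Lemma
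\ref{lem:cartier}, $d\mu$ is a multiple of both $\omega(x_0)$ and $\omega(y_0)$.
Thus $d\mu=0$, and the same lemma gives $\mu\in\Fp$.

Suppose that $\mu=0$. Then $dr(x_0)=0$, so $r(x_0)\in\Fp$ and
$\sigma(x_0)\in\Fp^\times$. By \eqref{eq:powers}, the element $z=x_0^{p-1}y_0$
is regular and $\sigma(z)=\sigma(y_0)$. The form
$\omega(z)=\omega(y_0)-\omega(x_0)$ is independent of $\omega(y_0)$. So $z/y_0$
is regular with $\sigma(z/y_0)=1$. This is impossible, as $\sigma$ does not take
the value $1$ on $U$.
\end{proof}

Replacing $f$ by $[\mu]\circ f$ changes neither $U$ nor $r$ nor $\sigma$. Until
the proof of Theorem \ref{thm:place}, we therefore assume that
\begin{equation}\label{eq:norm}
\omega(x)=\dlog\sigma(x)\qquad(x\in U).
\end{equation}
In particular $\sigma(x)$ is transcendental over $\Fp$ for every $x\in U$.

\subsubsection{General elements}
The next lemma provides enough regular elements to test with.

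\begin{lemma}\label{lem:dense}
The set $\omega(U)$ is not contained in a finite union of lines.
\end{lemma}

\begin{proof}
Let $m>0$ be prime to $p$ and put $s=\sigma(x_0)$. The forms $\omega(x_0^my_0)$
and $\omega(y_0)$ are independent. By \eqref{eq:powers} and Lemma
\ref{lem:menelaus}, we have $x_0^m\in U$ and $\sigma(x_0^m)=s^m$. Therefore
$1-x_0^m\in U$ and
\[ \omega(1-x_0^m)=\frac{ms^m}{s^m-1}\,\omega(x_0). \]
As $s$ is transcendental, these coefficients form an infinite set
$A\subset L^\times$. In the same way, $y_0$ gives an infinite set
$B\subset L^\times$. The products $(1-x_0^m)(1-y_0^{m'})$ are regular by Lemma
\ref{lem:menelaus}. So $\omega(U)$ contains the grid
$A\,\omega(x_0)+B\,\omega(y_0)$, which is Zariski dense in a plane.
\end{proof}

We say that a property holds for \emph{general} $z\in U$ if it holds whenever
$\omega(z)$ avoids some finite union of lines. By Lemma \ref{lem:dense},
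finitely many such properties can be satisfied at once. Translations and
multiplication by $-1$ preserve finite unions of lines; we use this without
comment.

\subsection{The place}

Let $H$ be the set of those $x\in F^\times$ for which there is $c\in L^\times$
such that
\[ xz\in U\quad\text{and}\quad\sigma(xz)=c\,\sigma(z)
   \qquad\text{for general }z\in U. \]
The element $c$ is unique, and we denote it by $\sigma(x)$. By Lemma
\ref{lem:menelaus}, $H$ contains $U$, and on $U$ the new $\sigma$ agrees with
the old one. The identities $(xx')z=x(x'z)$ and $x^{-1}z=(xz^{-1})^{-1}$ show
that $H$ is a group and that $\sigma:H\to L^\times$ is a homomorphism. Since
$x=(xz)/z$, the group $H$ is generated by $U$. Hence \eqref{eq:norm} holds on
all of $H$.

Let $M$ consist of $0$ and of those $x\in F^\times$ such that $xz$ is small for
general $z\in U$. Then $HM\subset M$, and small elements lie in $M$ by Lemma
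\ref{lem:menelaus}.

\begin{lemma}\label{lem:tri}
\begin{enumerate}[(i)]
\item Each $x\in F^\times$ satisfies exactly one of the conditions $x\in H$,
$x\in M$, $1/x\in M$. If $\omega(x)\neq0$, they mean respectively that $x$ is
regular, small, large.
\item We have $-1\in H$ and $M\cdot M\subset M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The three conditions imply that $xz$ is respectively regular, small, large
for general $z$. So they exclude each other. We have already seen that regular,
small and large elements satisfy the corresponding condition, which settles the
case $\omega(x)\neq0$. For arbitrary $x$, choose $z\in U$ with
$\omega(xz)\neq0$, and note that each condition is stable under multiplication
by $H$.

(ii) As $-1$ is its own inverse, it lies in $H$ by (i). Let $x,y\in M$ be
non-zero. After multiplying them by suitable elements of $U$, we may assume that
$\omega(x)$ and $\omega(y)$ are independent. Then $x$ and $y$ are small. By
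\eqref{eq:coll} and the identity
\[ 1-xy=(1-x)+x(1-y), \]
the form $\omega(1-xy)$ is a multiple of $\omega(x)$. It is also a multiple of
$\omega(xy)=\omega(x)+\omega(y)$. So it vanishes, and $xy$ is small.
\end{proof}

Put $\Ocal=H\cup M$, and extend $\sigma$ by $0$ on $M$. Then $\Ocal$ is closed
under multiplication and $\sigma$ is multiplicative. It remains to deal with the
addition.

\begin{lemma}\label{lem:add}
If $x\in\Ocal$, then $1-x\in\Ocal$ and $\sigma(1-x)=1-\sigma(x)$.
\end{lemma}

\begin{proof}
We may assume that $x\neq0,1$. Take a general $z\in U$, and put $s=\sigma(x)$,
$t=\sigma(z)$ and
\[ w=\frac{1-z}{1-xz},\qquad\text{so that}\qquad 1-w=\frac{(1-x)z}{1-xz}. \]

\emph{First case: $x\in M$.} Here $\omega(1-xz)=0$. So
$\omega(w)=\omega(1-z)$, which is a non-zero multiple of $\omega(z)$. The form
$\omega(1-w)=\omega(1-x)+\omega(z)$ is a multiple of $\omega(w)$. Hence
$\omega(1-x)$ is a multiple of $\omega(z)$, and as $z$ is general, this forces
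$\omega(1-x)=0$. It follows that $r(w)=r(1-z)$. So $w$ is regular, with
$\sigma(w)=1-t$ and $\sigma(1-w)=t$. The identity
\[ 1-x=\frac{(1-w)(1-z)}{wz} \]
now gives $1-x\in H$ and $\sigma(1-x)=1$.

\emph{Second case: $x\in H$ and $s\neq1$.} Here $xz\in U$. By \eqref{eq:sym}, we
have $w\in H$ and $\sigma(w)=(1-t)/(1-st)$. Moreover
\[ d\sigma(w)=\frac{(s-1)\,dt+t(1-t)\,ds}{(1-st)^2}\neq0, \]
because $dt/t=\omega(z)$ is not a multiple of $ds$ for general $z$. So
$\omega(w)\neq0$, and $w$ is regular by Lemma \ref{lem:tri}. Then $1-w\in U$ and
$\sigma(1-w)=(1-s)t/(1-st)$. Thus $1-x=(1-w)(1-xz)/z$ lies in $H$, and
$\sigma(1-x)=1-s$.

\emph{Third case: $x\in H$ and $s=1$.} We must show that $y=1-x$ lies in $M$. If
$1/y\in M$, the first case gives $-x/y=1-1/y\in H$. Then $y\in H$, contrary to
Lemma \ref{lem:tri}. If $y\in H$ and $\sigma(y)\neq1$, the second case gives
$s=1-\sigma(y)\neq1$. Finally, suppose that $y\in H$ and $\sigma(y)=1$. Then
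$1-w\in H$ and $\sigma(1-w)=t/(1-t)$. This differs from $1$, since $t$ is
transcendental. The second case, applied to $1-w$, gives
$\sigma(w)=1-t/(1-t)$. But $\sigma(w)=(1-t)/(1-st)=1$, a contradiction. By Lemma
\ref{lem:tri}, the only remaining possibility is $y\in M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:place}]
Applying $\sigma$ to $1-1/x_0=-(1-x_0)/x_0$, we find $\sigma(-1)=-1$. Let
$a,b\in\Ocal$ be non-zero. By Lemma \ref{lem:tri} we may assume that
$b/a\in\Ocal$. Lemma \ref{lem:add} then gives
\[ a+b=a\bigl(1-(-b/a)\bigr)\in\Ocal,\qquad
   \sigma(a+b)=\sigma(a)+\sigma(b). \]
So $\Ocal$ is a valuation ring with group of units $H$ and maximal ideal $M$,
and $\sigma$ is a place. Equation \eqref{eq:norm} holds on $H$, and $\dlog$ is
injective. Undoing the normalisation, we obtain the required formula with
$n=\mu^{-1}$.

Let $(\Ocal',\sigma',n')$ be a second triple, and let $M'$ be the maximal ideal
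of $\Ocal'$. Take $x\in U$. As seen in \S\ref{sec:spec}, both $x$ and $1-x$ must
be units of $\Ocal'$. By \eqref{eq:ratio} we get
$r(x)=\sigma'(x)/(\sigma'(x)-1)$. So $\sigma'=\sigma$ on $U$, and $n'=n$. Since
$U$ generates $H$, we have $H\subset\Ocal'^\times$ and $\sigma'=\sigma$ on $H$.
For $x\in M$, this gives $1-x\in\Ocal'$ and $\sigma'(1-x)=1$, so $x\in M'$. Thus
$\Ocal\subset\Ocal'$ and $M\subset M'$. For valuation rings this implies
$\Ocal=\Ocal'$, and therefore $\sigma=\sigma'$.
\end{proof}

\section{The reconstruction, the case of isomorphisms}\label{sec:isom}

To apply Theorem \ref{thm:place} to a field $F$ about which nothing is known, we
need a criterion for non-degeneracy in terms of the rings alone.

\begin{lemma}\label{lem:crit}
Suppose that $[L:L^p]\geq p^2$. Let $f:k_*(F)\to k_*(L)$ be a surjective
homomorphism whose kernel is generated by elements of degree one. Then $f$ is
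non-degenerate.
\end{lemma}

\begin{proof}
Put $V=k_1(L)$. By hypothesis, $k_2(L)$ is the quotient of $V\otimes V$ by the
span of the tensors $f\{x\}\otimes f\{1-x\}$.

Suppose that $f$ is degenerate. Then some line $\ell\subset\Omega_L^1$ through
$0$ contains $\dlog f\{x\}$ for every regular $x$. Let $V_0\subset V$ be the
inverse image of $\ell$ under $\dlog$. If $x$ is regular, so is $1-x$, and the
tensor attached to $x$ lies in $V_0\otimes V_0$. If $x$ is not regular, this
tensor is zero or of the form $v\otimes v$. Hence the natural map
$V\otimes V\to\bigwedge^2(V/V_0)$ factors through $k_2(L)$.

Choose $a\in L$ with $da\notin\ell$. By \eqref{eq:ratio}, the classes $\{a\}$
and $\{1-a\}$ are $\Fp$-linearly independent modulo $V_0$. This contradicts
$\{a,1-a\}=0$.
\end{proof}

\subsection{Positive characteristic}

\begin{thm}\label{thm:isom}
Let $L$ be a field of characteristic $p$ with $[L:L^p]\geq p^2$, and let $F$ be
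any field. Every isomorphism $f:k_*(F)\to k_*(L)$ can be written uniquely as
$f=[n]\circ\sigma_*$, with $n\in\Fp^\times$ and $\sigma:F\to L$ an isomorphism
of fields.
\end{thm}

\begin{proof}
By Lemma \ref{lem:crit}, $f$ is non-degenerate. Let $(\Ocal,\sigma,n)$ be given
by Theorem \ref{thm:place}, and let $M$ be the maximal ideal of $\Ocal$. The map
$f$ is injective and kills the classes of $1+M$, so
\begin{equation}\label{eq:units}
1+M\subset F^{\times p}.
\end{equation}
Let $x$ be a regular element. It is a unit of $\Ocal$ and not a $p$-th power.
The residue field of $\Ocal$ has characteristic $p$, so $F$ has characteristic
$0$ or $p$.

Suppose that $F$ has characteristic $0$, and let $u\in\Ocal^\times$. By
\eqref{eq:units}, $1+pu=(1+z)^p$ for some $z\in F$. Then $1+z$ is a unit with
residue $1$, so $z\in M$. Expanding gives $z^p=p(u-zc)$ with $c\in\Ocal$. Using
\eqref{eq:units} again, we get $pu\in F^{\times p}$. The choices $u=1$ and $u=x$
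show that $x$ is a $p$-th power, a contradiction.

So $F$ has characteristic $p$, and \eqref{eq:units} gives $M\subset F^p$. If
$m\in M$ were non-zero, then $x=(xm)/m$ would be a $p$-th power. Hence $M=0$, so
$\sigma$ is an embedding of $F$ in $L$ and $f=[n]\circ\sigma_*$.

As $k_2(F)\neq0$, we have $[F:F^p]\geq p^2$. The same argument gives
$f^{-1}=[n']\circ\tau_*$ for an embedding $\tau:L\to F$. The uniqueness in
Theorem \ref{thm:place}, applied to the identity of $k_*(L)$, shows that
$\sigma\tau$ is the identity of $L$. So $\sigma$ is an isomorphism. The
uniqueness of $(n,\sigma)$ is part of Theorem \ref{thm:place}.
\end{proof}

\begin{rem}
In particular, $k_*(L)$ is not isomorphic to the ring $k_*(F)$ of any field of
characteristic different from $p$.
\end{rem}

Embeddings are handled in the same way.

\begin{corr}
Let $F$ and $L$ be fields of characteristic $p$, with $[F:F^p]\geq p^2$. The
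injective homomorphisms $k_*(F)\to k_*(L)$ are exactly the maps
$[n]\circ\sigma_*$, where $n\in\Fp^\times$ and $\sigma:F\to L$ is an embedding
such that $L/\sigma(F)$ is separable.
\end{corr}

\begin{proof}
Let $f$ be injective. By \eqref{eq:ratio}, every element of
$F\smallsetminus F^p$ is regular. As $k_2(F)\neq0$, the map $f$ is
non-degenerate. The proof of Theorem \ref{thm:isom} shows that $M=0$, so
$f=[n]\circ\sigma_*$ for an embedding $\sigma$.

An extension is separable if and only if it preserves $p$-independence, or
equivalently if and only if $\Omega^1_F\otimes_FL\to\Omega^1_L$ is injective
\cite[\S26]{Mat}. By \eqref{eq:bgk}, non-zero elements $a_1,\dots,a_i$ are
$p$-independent exactly when $\{a_1,\dots,a_i\}\neq0$. So the injectivity of
$\sigma_*$ implies separability. Conversely, for a separable extension the maps
$\Omega^i_F\to\Omega^i_L$ are injective, and by \eqref{eq:bgk} so is $\sigma_*$.
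\end{proof}

\subsection{Lifting to characteristic $0$}

Recall that a \emph{Cohen ring} is a complete discrete valuation ring with
uniformiser $p$. Such a ring is determined up to isomorphism by its residue
field \cite{Coh}. Since Theorem \ref{thm:place} allows a source of
characteristic $0$, we can transfer Theorem \ref{thm:isom} to this setting.

\begin{corr}\label{cor:cohen}
Let $K$ and $K'$ be complete discretely valued fields of characteristic $0$,
with residue fields $\kappa$ and $\kappa'$ of characteristic $p$. Suppose that
$[\kappa':\kappa'^p]\geq p^2$ and $k_*(K)\cong k_*(K')$. Then
$\kappa\cong\kappa'$. If both valuation rings are Cohen rings, then $K\cong K'$.
\end{corr}

\begin{proof}
Let $g:k_*(K)\to k_*(K')$ be an isomorphism. Write $R$ for the valuation ring of
$K$, $\mm$ for its maximal ideal and $W\subset k_1(K)$ for the image of $1+\mm$.
Define $W'\subset k_1(K')$ likewise. We first show that $g(W)=W'$.

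Let $\pi'$ be a uniformiser of $K'$, and let $s:k_*(K')\to k_*(\kappa')$ be the
specialisation with $n=1$ and $s\{\pi'\}=0$. Its kernel in degree one is
$W'+\Fp\{\pi'\}$. This space generates the whole kernel, because every Steinberg
relation of $\kappa'$ lifts to $K'$. By Lemma \ref{lem:crit}, $f=s\circ g$ is
non-degenerate. Let $(\Ocal,\sigma,n)$ be the associated triple and $M$ the
maximal ideal of $\Ocal$. As $p\in M$, we have $\Ocal\neq K$.

The subgroup $K^{\times p}$ is open for the topology of $R$. If the valuation
rings $\Ocal$ and $R$ were independent, the approximation theorem
\cite[Thm.~2.4.1]{EP} would give $K^\times=(1+M)K^{\times p}$, and $f$ would
vanish in degree one. So they are dependent. Since $R$ has rank one, this means
that $\Ocal\subset R$ and $\mm\subset M$. Hence $f(W)=0$, that is,
\[ g(W)\subset W'+\Fp\{\pi'\}. \]
The same holds with $u\pi'$ in place of $\pi'$, where $u$ is a unit whose
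residue is not a $p$-th power. Intersecting the two spaces, we get
$g(W)\subset W'$.

The place $\sigma$ induces a place from $\kappa$ to $\kappa'$ with the same
image. A specialisation along it is non-degenerate, so $k_2(\kappa)\neq0$ and
$[\kappa:\kappa^p]\geq p^2$. We may therefore exchange $K$ and $K'$, and we
obtain $g(W)=W'$.

For any uniformiser $\pi$ of $K$, the quotient of $k_*(K)$ by the ideal
generated by $W$ is
\[ A=k_*(\kappa)\oplus\{\pi\}\cdot k_{*-1}(\kappa),\qquad\{\pi\}^2=0, \]
see \cite[\S7.1]{GS}. An element of $A_1\smallsetminus k_1(\kappa)$ is a
non-zero multiple of the class of a uniformiser, so its annihilator in $A_1$ has
dimension one. The annihilator of a non-zero $\{a\}\in k_1(\kappa)$ contains the
two $\Fp$-independent classes $\{a\}$ and $\{1-a\}$. So the graded ring $A$
determines its subspace $k_1(\kappa)$, and hence its subring $k_*(\kappa)$. The
same is true for $K'$. Therefore $g$ induces $k_*(\kappa)\cong k_*(\kappa')$,
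and Theorem \ref{thm:isom} gives $\kappa\cong\kappa'$. The last assertion
follows from Cohen's theorem.
\end{proof}

\section{Final remarks}

We end with the two hypotheses that were used: non-degeneracy, and the bound on
$[L:L^p]$.

\subsection{Degenerate homomorphisms}

For odd $p$, the degenerate homomorphisms are accounted for by the classical
theory of rigid elements. Let $f$ be degenerate and put
$\omega(x)=\dlog f\{x\}$. Let $\ell$ be a line through $0$ containing the images
of the regular elements. Put $T=\ker\omega$ and $B=\omega^{-1}(\ell)$. Then
$-1\in T$, and $T+xT\subset T\cup xT$ for all $x\in F^\times\smallsetminus B$.

By \cite[Thm.~2.16]{AEJ}, there are a valuation ring $\Ocal$ with maximal ideal
$M$ and a subgroup $\hat B$ of $F^\times$, containing $B$ with index at most
$2$, such that $1+M\subset T$ and $\Ocal^\times\subset\hat B$. As $F^\times/B$
is killed by $p$, we have $\hat B=B$. Thus $f$ induces a homomorphism
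$k_*(\Ocal/M)\to k_*(L)$ which vanishes in degrees $\geq2$.

\subsection{The bound $p^2$}\label{sec:sharp}

If $[L:L^p]\leq p$, then $k_i(L)=0$ for $i\geq2$, and the ring $k_*(L)$ records
only the dimension of $k_1(L)$. For instance, all global fields of
characteristic $p$ have isomorphic rings $k_*$, and so do all perfect fields.
Together with Theorem \ref{thm:isom}, this says exactly when two fields of
characteristic $p$ have isomorphic Milnor rings modulo $p$.

In characteristic $0$ the picture is less complete. The proof of Corollary
\ref{cor:cohen} discards the principal units, and it says nothing when
$[\kappa:\kappa^p]=p$. We leave that case open.

\begin{ques}
Let $K$ be the fraction field of a Cohen ring whose residue field $\kappa$
satisfies $[\kappa:\kappa^p]=p$. Does $k_*(K)$ determine $\kappa$?
\end{ques}

\end{document}
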